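\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\sr}{\operatorname{sr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lg}{\operatorname{Lg}}
\newcommand{\cG}{\mathcal{G}}

\title{Free Minimal Actions of Higher Stable Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a free minimal action of a two-step nilpotent locally compact group on a compact metrizable space whose crossed product is simple, stably finite and of stable rank two. From corners of such crossed products we obtain minimal principal amenable \'etale groupoids, with no twist, whose $C^*$-algebras have any prescribed stable rank greater than one and which fail dynamical comparison. These algebras are AH limits whose connecting maps are diagonal over every small open set.
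\end{abstract}
\maketitle

Villadsen \cite{vil} showed that a simple AH algebra can have any stable rank. Simple finite algebras that come from topological dynamics have behaved very differently. Elliott, Ho and Toms \cite{eht} proved that simple AH algebras with diagonal maps have stable rank one. Lutley \cite{lutley} (see also \cite{al}) carried this over to diagonal subhomogeneous algebras and deduced it for the crossed product of every minimal homeomorphism. Neither result restricts the dimension of the spaces. Stable rank one has since been proved for minimal almost finite groupoids \cite{suzuki}, for free minimal actions with the uniform Rokhlin property and comparison, including those of $\mathbb{Z}^d$ \cite{liniu}, and for some nonnuclear crossed products \cite{bgk}. By recent work of Glasner and Liu \cite{gl} and of Elek and Tim\'ar \cite{et}, it holds for all free minimal actions of countable amenable groups on finite dimensional spaces, and for all minimal principal amenable Cantor groupoids with an invariant measure. Kerr and Petrakos \cite{kp}, writing about discrete groups, record the possibility that simple tracial crossed products of commutative algebras always have stable rank one. Villadsen's algebras do have groupoid models \cite{liraad}, as does R\o rdam's algebra with a finite and an infinite projection \cite{km}, but there the line bundles responsible for the pathology are supplied by a twist.

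We show that dynamics alone can produce higher stable rank. The group
$$G=\Big(\bigoplus_{i\geq 1}\mathbb{Z}/4\Big)\rtimes\prod_{i\geq 1}\{\pm1\}$$
is locally compact, second countable and nilpotent of class two. We give it free, minimal, distal, uniquely ergodic actions whose crossed products have stable rank two (Theorem~\ref{main}). Dividing by the compact factor yields minimal principal amenable \'etale groupoids whose untwisted $C^*$-algebras realize each of the stable ranks $2,3,\ldots,\infty$ (Corollary~\ref{groupoids}). To our knowledge these are the first simple stably finite algebras of either kind whose stable rank is not one. The groupoids also contain clopen sets of arbitrarily small measure that are not subequivalent to their complements, so the comparison theorems of \cite{et,lmw} for minimal amenable ample groupoids do not extend to general unit spaces. Our group is not discrete and our spaces are infinite dimensional. We do not settle the question for discrete groups.

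The idea of finding a line that is twisted against everything else in the algebra, and then applying a relative Euler class argument, is Villadsen's. His argument cannot be applied to the diagonal of an untwisted groupoid, because the bundles that occur there are permutation bundles and always have a nowhere vanishing section. We use instead a line on which the monodromy acts by a character of multiplicity one, and we insert the summands needed for simplicity where that character does not occur. Groups of the form $(\bigoplus\Gamma_i)\rtimes\prod F_i$ were used for a different purpose in \cite{suzuki2}.

In section 1 we define the algebras and identify them with corners of crossed products and with groupoid algebras. Section 2 contains the Borsuk--Ulam theorem that we need, and section 3 uses it to estimate the stable rank. In section 4 we choose the remaining parameters so that the actions are minimal. The main theorem and its consequences are in section 5.

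\section{Locally Diagonal Algebras}

\begin{dfn}
Let a finite group $\Gamma$ act freely and smoothly on a compact manifold $Y$, and by unitaries $U_\gamma$ on a finite dimensional Hilbert space $H$. We write $C_\Gamma(Y,H)$ for the algebra of continuous functions $a:Y\to B(H)$ such that $a(\gamma y)=U_\gamma a(y)U_\gamma^*$ for all $\gamma$ and $y$.
\end{dfn}

This is the algebra of endomorphisms of the vector bundle $Y\times_\Gamma H$ over $Y/\Gamma$. In particular, an element that vanishes nowhere is full, and every tracial state is given by integrating the normalized trace $\tr a(y)$ against a probability measure.

Fix positive integers $d_0,d_1,\ldots$ and let $S_i$ be the unit sphere of $\mathbb{R}^{d_i+1}$. For $n\geq0$ put
$$Y_n=S_0\times\cdots\times S_n,\qquad V_n=(\mathbb{Z}/4)^n,\qquad K_n=\{\pm1\}^n,$$
and $H_n=\ell^2(V_n)=\ell^2(\mathbb{Z}/4)^{\otimes n}$. An element $\epsilon\in K_n$ multiplies the factor $S_i$ of $Y_n$ and the $i$th coordinate of $V_n$ by $\epsilon_i$, for $1\leq i\leq n$, and it fixes $S_0$. The action on $Y_n$ is free. The action on $V_n$ gives permutation unitaries $U_\epsilon$ on $H_n$. Set
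$$D_n=C(Y_n,B(H_n)),\qquad A_n=C_{K_n}(Y_n,H_n).$$
Then $A_n$ is the fixed point algebra of the action $(\epsilon\cdot a)(y)=U_\epsilon a(\epsilon y)U_\epsilon^*$ on $D_n$.

The group $R_n=\prod_{i=0}^n SO(d_i+1)$ acts transitively on $Y_n$ and commutes with $K_n$. Fix elements $r_n\in R_n$. They are arbitrary until section 4. Let $e$ be the projection of $\ell^2(\mathbb{Z}/4)$ onto the span of $\delta_1$ and $\delta_3$.

\begin{dfn}
The map $\phi_n:D_n\to D_{n+1}$ is given, for $y\in Y_n$ and $s\in S_{n+1}$, by
$$\phi_n(a)(y,s)=a(y)\otimes e+a(r_ny)\otimes(1-e).$$
We write $\phi_{m,n}=\phi_{m-1}\circ\cdots\circ\phi_n$.
\end{dfn}

The map $\phi_n$ is unital, injective and $K_n$-equivariant. Its range is fixed by the last sign in $K_{n+1}$, since $e$ commutes with the permutation $\delta_w\mapsto\delta_{-w}$. Thus $\phi_n(A_n)\subseteq A_{n+1}$, and we define
$$D=\lim(D_n,\phi_n),\qquad A=\lim(A_n,\phi_n).$$
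The compact group $K=\prod_{i\geq1}\{\pm1\}$ acts on $D$, acting on $D_n$ through $K_n$. Averaging over $K$ shows that $A=D^K$.

The system defining $D$ is diagonal in the sense of \cite{eht}. The one defining $A$ is given by the same formula, so it is diagonal over every sufficiently small open subset of $Y_{n+1}/K_{n+1}$. The only difference is that the order of the diagonal entries changes along some loops.

We now describe these algebras dynamically. Let $V=\bigcup_nV_n=\bigoplus_{i\geq 1}\mathbb{Z}/4$, with the discrete topology, and let $G=V\rtimes K$. This group is second countable, and $K$ is a compact open subgroup. The subgroup $2V$ is central and $G/2V$ is abelian, so $G$ is nilpotent of class two. In particular it is amenable and unimodular.

Put $X_n=V_n\times Y_n$ and define surjections $\pi_n:X_{n+1}\to X_n$ by
$$\pi_n\big((v,w),(y,s)\big)=\begin{cases}(v,y)&\text{if $w\in\mathbb{Z}/4$ is odd,}\\ (v,r_ny)&\text{if $w$ is even.}\end{cases}$$
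Let $X=\varprojlim(X_n,\pi_n)$, a compact metrizable space. For $m\geq n$, the open subgroup $V_n\rtimes K$ of $G$ acts on $X_m$ by
$$(u,\epsilon)(v,y)=(u+\epsilon v,\epsilon y),$$
and $\pi_m$ is equivariant. These actions are compatible as $n$ grows, so they define a continuous action of $G$ on $X$.

\begin{lemma}\label{action}
The action of $G$ on $X$ is free and distal. There is a $K$-equivariant isomorphism $C(X)\rtimes V\cong D$.
\end{lemma}
\begin{proof}
If $(u,\epsilon)$ fixes a point of $X$, then it fixes a point of $X_m$ for every large $m$. Since $K_m$ acts freely on $Y_m$, we get $\epsilon=1$, and then $u=0$.

Each $x\in X$ determines a sequence $v(x)\in\prod_i\mathbb{Z}/4$. Let $x\neq x'$. If $v(x)$ and $v(x')$ differ in the $i$th place, then so do $v(gx)$ and $v(gx')$ for every $g\in G$. If $v(x)=v(x')$, then each $\pi_m$ applies the same rotation to the images of both points. The distance between their $S_i$-coordinates in $X_m$ is therefore independent of $m\geq i$, and it is positive for some $i$. Computing with $m$ large shows that this distance is unchanged when we pass to $gx$ and $gx'$. Hence the action is distal.

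Identify $C(X_n)\rtimes V_n$ with $D_n$ by sending $f\in C(X_n)$ to the function whose value at $y$ is multiplication by $f(\,\cdot\,,y)$, and sending $u\in V_n$ to the constant function whose value is translation by $u$. This is $K_n$-equivariant. On these generators, $\phi_n$ sends $f$ to $f\circ\pi_n$ and $u$ to $u$. Passing to the limit gives the isomorphism.
\end{proof}

\begin{lemma}\label{corner}
The algebra $C(X)\rtimes G$ has a full projection $p$ with $p(C(X)\rtimes G)p\cong A$. It is the closure of an increasing union of subalgebras $C_n$, where $C_n$ is a quotient of $C_{K_n}(Y_n,H_n\otimes\ell^2(K_n))$.
\end{lemma}
\begin{proof}
By Lemma~\ref{action} and \cite[Proposition 3.11]{williams}, $C(X)\rtimes G\cong D\rtimes K$. Since $D$ is unital, this algebra contains $C^*(K)$. Write $z_\epsilon$ for the unitary multiplier given by $\epsilon\in K$, and let $p_n\in C^*(K)$ be the average of the $z_\epsilon$ over the open subgroup $\prod_{i>n}\{\pm1\}$. The projection $p_n$ commutes with $D_n$ and with every $z_\epsilon$. Hence
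$$C_n=\operatorname{span}\{az_\epsilon p_n:a\in D_n,\ \epsilon\in K_n\}$$
is a quotient of $D_n\rtimes K_n$. The regular representation identifies $D_n\rtimes K_n$ with $C_{K_n}(Y_n,H_n\otimes\ell^2(K_n))$. We have $C_n\subseteq C_{n+1}$, because $p_n$ is the average of $p_{n+1}$ and $z_\epsilon p_{n+1}$, where $\epsilon$ changes only the sign with index $n+1$. The elements $z_\epsilon p_n$ span a dense subspace of $C^*(K)$, so $\bigcup_nC_n$ is dense in $D\rtimes K$.

Let $p=p_0$. In $C_n$ it is the image of the constant projection of $H_n\otimes\ell^2(K_n)$ onto $H_n\otimes\mathbb{C}1$. It is therefore full in every $C_n$, and so in $D\rtimes K$. Finally $pC_np=A_np$, so $a\mapsto ap$ is a homomorphism from $A$ onto $p(D\rtimes K)p$. It is injective, since $ap$ is the constant function with value $a$ in $C(K,D)\subseteq D\rtimes K$.
\end{proof}

The group $K$ acts freely by automorphisms on the transformation groupoid $V\ltimes X$, by $\epsilon(u,x)=(\epsilon u,\epsilon x)$. Let $\cG=(V\ltimes X)/K$. This is a second countable locally compact Hausdorff groupoid with unit space $X/K$.

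\begin{lemma}\label{groupoid}
The groupoid $\cG$ is \'etale, principal and amenable. It is an increasing union of compact open subgroupoids, and $C^*(\cG)\cong A$.
\end{lemma}
\begin{proof}
For $u\in V$, the stabilizer $K_u$ of $u$ has finite index in $K$. The space $\cG$ is the disjoint union of the spaces $X/K_u$, one for each $K$-orbit in $V$. On $X/K_u$ the source map is the quotient by the free action of the finite group $K/K_u$, which is a covering map. So $\cG$ is \'etale. If the class of $(u,x)$ has equal source and range, then $ux\in Kx$, and $u=0$ by freeness. So $\cG$ is principal.

The subgroupoids $\cG_n=(V_n\ltimes X)/K$ are compact and open, and they increase to $\cG$. The uniform probability measures on the fibres of $\cG_n$ vary continuously and are $\cG_n$-invariant. Hence $\cG$ is amenable.

The quotient map $V\ltimes X\to\cG$ is a homomorphism that is bijective on each source fibre. It therefore identifies the convolution algebra $C_c(\cG)$ with $C_c(V\ltimes X)^K$ and intertwines the regular representations. So $C^*(\cG)=C^*_r(\cG)$ is the closure of $C_c(V\ltimes X)^K$ in $D$. Averaging over $K$ preserves $C_c(V\ltimes X)$, so this closure is $D^K=A$.
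\end{proof}

\section{Equivariant Maps on Products of Spheres}

The next lemma is a relative form of the Borsuk--Ulam theorem for products of spheres; compare \cite{fh,ramos}. We include the proof.

For $n\leq m$, let $T=S_{n+1}\times\cdots\times S_m$, and let $L\subseteq K_m$ be the subgroup of those $\epsilon$ whose first $n$ entries are $1$. It acts freely on $T$. Let $\Delta$ be the closed unit ball of a Euclidean space $Z$. We allow $Z=0$, in which case the boundary of $\Delta$ is empty.

\begin{lemma}\label{bu}
For $n<i\leq m$, let $W_i$ be a real representation of $L$ with $\dim W_i\leq d_i$, on which the $i$th sign acts as $-1$ and all later signs act trivially. Let
$$F=(F_0,F_1):\Delta\times T\to Z\oplus\bigoplus_{i=n+1}^mW_i$$
be continuous and $L$-equivariant, where $L$ acts trivially on $Z$. If $|F_0(z,s)-z|<1$ whenever $|z|=1$, then $F$ has a zero.
\end{lemma}
\begin{proof}
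Restricting to great subspheres, we may assume $\dim W_i=d_i$. Split $W_i$ into $d_i$ one dimensional representations. By hypothesis their characters have the form
$$\epsilon\mapsto\epsilon_i\prod_{l\in I_{i,j}}\epsilon_l,\qquad I_{i,j}\subseteq\{n+1,\ldots,i-1\},\quad 1\leq j\leq d_i.$$
Write points of $S_i$ as $s_i=(s_{i,0},\ldots,s_{i,d_i})$, and define an equivariant map
$$F'(z,s)=\Big(z,\ \Big(s_{i,j}\prod_{l\in I_{i,j}}s_{l,0}\Big)_{n<i\leq m,\ 1\leq j\leq d_i}\Big).$$
Suppose $F'(z,s)=0$. Then $z=0$. If we know that $s_{l,0}=\pm1$ for all $n<l<i$, then $s_{i,j}=0$ for all $j\geq1$, and so $s_{i,0}=\pm1$. By induction on $i$, the zeros of $F'$ form a single $L$-orbit. At the zero where every $s_{i,0}$ equals $1$, the functions $z$ and $s_{i,j}$ with $j\geq1$ are local coordinates, and in these coordinates the derivative of $F'$ is the identity.

Equivariant maps such as $F$ and $F'$ are sections of a vector bundle over the compact manifold with boundary $M=\Delta\times T/L$, and the rank of this bundle equals $\dim M$. We have shown that the section $F'$ has exactly one zero, which is interior and transverse.

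Suppose $F$ has no zero. After a small perturbation we may assume that it is smooth. On the boundary of $M$, the first component of $\theta F+(1-\theta)F'$ is at distance less than $1$ from the unit vector $z$, for every $\theta\in[0,1]$. So this homotopy has no zero on the boundary. The number of zeros modulo $2$ of a section transverse to the zero section is invariant under such homotopies. It is $1$ for $F'$ and $0$ for $F$, which is a contradiction.
\end{proof}

\section{Columns in Locally Diagonal Algebras}

For a unital $C^*$-algebra $B$, let $\Lg_k(B)$ be the open set of tuples $(b_1,\ldots,b_k)$ for which $\sum_jb_j^*b_j$ is invertible. The stable rank $\sr(B)$ is the least $k$ such that $\Lg_k(B)$ is dense in $B^k$. For non-unital $B$ one passes to the unitization. Stable rank does not increase under quotients, and the stable rank of an inductive limit is at most the lower limit of the stable ranks \cite[Theorems 4.3 and 5.1]{rieffel}.

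Our upper bounds come from the following special case of a theorem of Nistor \cite{nistor}.

\begin{lemma}\label{upper}
If $\dim Y\leq2k\dim H$, then $\sr(C_\Gamma(Y,H))\leq k+1$.
\end{lemma}
\begin{proof}
Let $N=\dim H$ and $E=Y\times_\Gamma H$. A $(k+1)$-tuple in $C_\Gamma(Y,H)$ is a section of $\operatorname{Hom}(E,E^{k+1})$, and it lies in $\Lg_{k+1}$ exactly when it is injective at each point. For $1\leq j\leq N$, the maps of rank $N-j$ form a submanifold of real codimension $2j(kN+j)>\dim Y$. By transversality, the sections that avoid these submanifolds are dense.
\end{proof}

For the lower bounds we use the unit vector
$$\eta=\tfrac{1}{\sqrt2}(\delta_1-\delta_3)\in\ell^2(\mathbb{Z}/4).$$
The permutation $\delta_w\mapsto\delta_{-w}$ sends $\eta$ to $-\eta$ and fixes the three dimensional space $\eta^\perp$ pointwise. For $m\geq n$ let $J:H_n\to H_m$ be the isometry $J\xi=\xi\otimes\eta^{\otimes(m-n)}$. Write points of $Y_m$ as $(y,s)\in Y_n\times T$. Since $e\eta=\eta$, we have
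\begin{equation}\label{persist}
\phi_{m,n}(a)(y,s)J=Ja(y)\qquad(a\in A_n).
\end{equation}
Thus the rotations $r_i$ are invisible on the range of $J$. The next lemma says that the rest of $H_m$ cannot be used to remove a kernel that appears there.

\begin{lemma}\label{kernel}
Suppose $d_i\geq6k\cdot4^{i-1}$ for all $i>n$. Let $\Delta$ be the closed unit ball of a real subspace $Z$ of $H_n^k$, let $\iota:\Delta\to Y_n$ be continuous, and let $\xi\in H_n$. Let $m\geq n$ and $b_1,\ldots,b_k\in A_m$, and suppose that
$$F_0(z,s)=\big(J^*b_j(\iota(z),s)J\xi\big)_{j=1}^k$$
takes values in $Z$ and satisfies $|F_0(z,s)-z|<1$ whenever $|z|=1$. Then there is a point of $Y_m$ at which all of $b_1,\ldots,b_k$ annihilate $J\xi$.
\end{lemma}
\begin{proof}
For $\epsilon\in L$ let $\chi(\epsilon)=\prod_i\epsilon_i$. Then $U_\epsilon J=\chi(\epsilon)J$. So for $b\in A_m$,
$$b(y,\epsilon s)J\xi=U_\epsilon b(y,s)U_\epsilon^*J\xi=\chi(\epsilon)U_\epsilon\,b(y,s)J\xi.$$
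Hence $F(z,s)=(b_j(\iota(z),s)J\xi)_{j=1}^k$ is equivariant when $L$ acts on each copy of $H_m$ by $\epsilon\mapsto\chi(\epsilon)U_\epsilon$.

In this representation the $i$th sign acts only on the $i$th tensor factor, where it fixes $\eta$ and is $-1$ on $\eta^\perp$. Consider the invariant decomposition
$$H_m=JH_n\oplus\bigoplus_{i=n+1}^m\Big(H_{i-1}\otimes\eta^\perp\otimes\eta^{\otimes(m-i)}\Big).$$
The group $L$ acts trivially on $JH_n$. Let $W_i$ be the sum of $k$ copies of the summand with index $i$. On $W_i$ the $i$th sign acts as $-1$ and all later signs act trivially. Its real dimension is $2k\cdot3\cdot4^{i-1}\leq d_i$. The component of $F$ in $(JH_n)^k\cong H_n^k$ is $F_0$. So Lemma~\ref{bu} applies, and $F$ has a zero.
\end{proof}

\begin{lemma}\label{lower}
Suppose that, for some $n$, we have $\dim Y_n\geq2k\cdot4^n$ and $d_i\geq6k\cdot4^{i-1}$ for all $i>n$. Then $\sr(A)>k$.
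\end{lemma}
\begin{proof}
Let $Z=H_n^k$, which has real dimension $2k\cdot4^n$, and let $\xi\in H_n$ be a unit vector. Since $K_n$ acts freely on $Y_n$, there is an embedding $\iota:\Delta\to Y_n$ such that the $K_n$-translates of $\iota(\Delta)$ are pairwise disjoint. For $z=(z_1,\ldots,z_k)\in\Delta$, let $a_j(\iota(z))$ be the operator that sends $\xi$ to $z_j$ and vanishes on $\xi^\perp$. Extend $a_j$ equivariantly to the translates of $\iota(\Delta)$, extend it continuously to $Y_n$, and average over $K_n$. This gives $a_j\in A_n$ with $a_j(\iota(z))\xi=z_j$.

Let $m\geq n$, and let $b_1,\ldots,b_k\in A_m$ satisfy $\|b_j-\phi_{m,n}(a_j)\|<k^{-1/2}$. By \eqref{persist}, the function $F_0$ of Lemma~\ref{kernel} satisfies
$$|F_0(z,s)-z|^2\leq\sum_{j=1}^k\|b_j-\phi_{m,n}(a_j)\|^2<1.$$
By that lemma $\sum_jb_j^*b_j$ has a kernel at some point of $Y_m$. It is therefore not invertible in $A_m$, nor in $A$. Since $\Lg_k(A)$ is open and $\bigcup_mA_m$ is dense, no tuple $(b_j)$ in $A^k$ with $\max_j\|b_j-a_j\|<k^{-1/2}$ lies in $\Lg_k(A)$.
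\end{proof}

The same vector obstructs comparison. For $n\geq1$ let $e_n\in A_n$ be the constant projection $e^{\otimes n}$. Under Lemma~\ref{groupoid} it is the indicator function of the clopen set $O_n\subseteq X/K$ on which the first $n$ entries of $v(x)$ are odd.

\begin{lemma}\label{comparison}
Suppose $d_i\geq6k\cdot4^{i-1}$ for all $i\geq1$. Then, for every $n\geq1$, the projection $e_n$ is not subequivalent over $A$ to the direct sum of $k$ copies of $1-e_n$.
\end{lemma}
\begin{proof}
Suppose it is. Then $e_n=\sum_{j=1}^kw_j^*w_j$ with $w_j\in(1-e_n)Ae_n$. By approximation there are $m\geq n$ and $b_j\in(1-e_n)A_me_n$ with $\sum_jb_j^*b_j\geq e_n/2$. The image of $e_n$ in $A_m$ is the constant $e^{\otimes n}\otimes1$, which fixes $\eta^{\otimes m}$. So $b_j\eta^{\otimes m}$ is orthogonal to $\eta^{\otimes m}$ at every point. Apply Lemma~\ref{kernel} starting from stage $0$, with $H_0=\mathbb{C}$, $\xi=1$ and $Z=0$. It gives a point at which every $b_j$ annihilates $\eta^{\otimes m}$. This contradicts $\sum_jb_j^*b_j\geq e_n/2$.
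\end{proof}

\section{Minimality and Traces}

Nothing in section 3 depends on the rotations $r_n$, so we are free to use them to make the limit simple. Give $Y_n$ its $R_n$-invariant probability measure. Define $P_n:C(Y_n)\to C(Y_{n+1})$ by
$$(P_nf)(y,s)=\tfrac12\big(f(y)+f(r_ny)\big),$$
and put $P_{m,n}=P_{m-1}\cdots P_n$. These maps are unital and positive, and they preserve integrals. For $a\in D_n$ we have
\begin{equation}\label{trace}
\tr\phi_{m,n}(a)=P_{m,n}(\tr a).
\end{equation}

\begin{lemma}\label{random}
The rotations $r_n$ can be chosen so that, for every $n$ and every $f\in C(Y_n)$, the functions $P_{m,n}f$ converge uniformly to $\int f$ as $m\to\infty$.
\end{lemma}
\begin{proof}
Choose the $r_n$ independently, each according to Haar measure on $R_n$. Fix $n$ and $l$, and let $\mathcal{P}\subseteq C(Y_n)$ be the space of restrictions of polynomials of degree at most $l$ that have integral zero. It is finite dimensional and $R_n$-invariant. For $j\geq n$, the rotation $r_j$ acts on the factor $Y_n$ of $Y_j$ through its image in $R_n$, which is Haar distributed. We may therefore regard each $P_j$ with $j\geq n$ as an operator on $\mathcal{P}$.

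Let $f\in\mathcal{P}$. Since $R_n$ acts transitively, the expectation of $f\circ r_j$ is $\int f=0$. Hence
$$\mathbb{E}\|P_jf\|_2^2=\tfrac12\|f\|_2^2+\tfrac12\operatorname{Re}\mathbb{E}\langle f\circ r_j,f\rangle=\tfrac12\|f\|_2^2.$$
By independence, $\mathbb{E}\|P_{m,n}f\|_2^2=2^{n-m}\|f\|_2^2$. This is summable in $m$, so almost surely $\|P_{m,n}f\|_2\to0$. As $\mathcal{P}$ is finite dimensional, the convergence is uniform. Almost surely this holds for all $n$ and $l$ and all $f$ in a basis of the corresponding space $\mathcal{P}$. The lemma follows, since polynomials are dense in $C(Y_n)$ and each $P_{m,n}$ is a unital contraction.
\end{proof}

From now on we fix rotations as in Lemma~\ref{random}.

\begin{lemma}\label{simple}
The algebras $A$ and $D$ are simple, and each has a unique tracial state. The actions of $V$ and of $G$ on $X$ are minimal and uniquely ergodic, and $\cG$ is minimal.
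\end{lemma}
\begin{proof}
Let $a\in A_n$ be positive and non-zero. By \eqref{trace} and Lemma~\ref{random}, the function $\tr\phi_{m,n}(a)$ is strictly positive for large $m$, so $\phi_{m,n}(a)$ is full in $A_m$. Every non-zero closed ideal of $A$ contains such an element $a$. Hence $A$ is simple.

The states $a\mapsto\int\tr a$ on the algebras $A_n$ are compatible and define a tracial state $\tau$ on $A$. If $\tau'$ is any tracial state and $a\in A_n$, then for each $m\geq n$ the number $\tau'(a)$ is an average of values of $P_{m,n}(\tr a)$. So $\tau'(a)=\tau(a)$. The same arguments apply to $D$.

Let $f\in C(X_n)\subseteq D_n$. By \eqref{trace}, the average of $f$ over the $V_m$-orbit of a point of $X$ is a value of $P_{m,n}(\tr f)$. These averages converge uniformly to $\tau(f)$, which is positive when $f$ is positive and non-zero. So $X$ has exactly one $V$-invariant probability measure, and every $V$-orbit meets every non-empty open set. The measure is $K$-invariant because $K$ normalizes $V$. The statements for $G$ and $\cG$ follow.
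\end{proof}

\section{The Main Theorem}

\begin{theorem}\label{main}
Let $G=(\bigoplus_i\mathbb{Z}/4)\rtimes\prod_i\{\pm1\}$, and let $t\in\{2,3,\ldots,\infty\}$. There is a free, minimal, distal and uniquely ergodic action of $G$ on a compact metrizable space $X$ with the following properties.
\begin{enumerate}
\item The crossed product $C(X)\rtimes G$ is simple, nuclear and stably finite, and it has stable rank two.
\item Its corner by the averaging projection of $\prod_i\{\pm1\}$ is a simple unital AH algebra with a unique tracial state and stable rank $t$.
\item The crossed product by the cocompact discrete subgroup $\bigoplus_i\mathbb{Z}/4$ is simple and has stable rank one.
\end{enumerate}
\end{theorem}
\begin{proof}
If $t=k+1$ is finite, take
$$d_0=2k,\qquad d_i=6k\cdot4^{i-1}\quad(i\geq1).$$
Then $\dim Y_n=2k\cdot4^n$. Lemma~\ref{lower} with $n=0$ gives $\sr(A)>k$. Lemma~\ref{upper} gives $\sr(A_n)\leq k+1$ for all $n$. So $\sr(A)=t$.

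If $t=\infty$, take $d_0=2$ and $d_i=6i\cdot4^{i-1}$ for $i\geq 1$. For any $k$, the hypotheses of Lemma~\ref{lower} hold with $n=2k$, because $d_n=3k\cdot4^n$. So $\sr(A)=\infty$.

In both cases, choose the rotations by Lemma~\ref{random}. The dynamical properties and statement (2) then follow from Lemmas~\ref{action}, \ref{corner} and \ref{simple}.

By Lemma~\ref{corner} and Brown's theorem \cite{brown}, $C(X)\rtimes G$ is stably isomorphic to $A$. It is therefore simple, nuclear and stably finite. Stable rank one is invariant under stable isomorphism \cite[Theorem 3.6]{rieffel}, so $\sr(C(X)\rtimes G)\geq2$. For large $n$ we have
$$\dim Y_n\leq2\cdot8^n=2\dim(H_n\otimes\ell^2(K_n)).$$
By Lemma~\ref{upper}, the algebras $C_n$ of Lemma~\ref{corner} then have stable rank at most two, and so does their limit. This proves (1).

Finally, $C(X)\rtimes V\cong D$ is a simple unital AH algebra with diagonal maps. It has stable rank one by \cite{eht}, which proves (3).
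\end{proof}

Parts (2) and (3) show that the theorems of \cite{eht} and \cite{lutley} fail if the connecting maps are only required to be diagonal locally. They also give an action of a compact abelian group on a simple unital algebra of stable rank one whose fixed point algebra is simple and has any prescribed higher stable rank. The fact that $K$ is not normal in $G$ is essential to the construction. If it were normal, then $C(X)\rtimes G$ would be Morita equivalent to the crossed product of $X/K$ by the discrete group $G/K$.

Let $O$ and $O'$ be clopen sets of units in an \'etale groupoid with compact unit space. Recall that $O$ is \emph{subequivalent} to $O'$ if there are finitely many open bisections whose sources cover $O$ and whose ranges are pairwise disjoint subsets of $O'$. Dynamical comparison requires this to happen whenever $\mu(O)<\mu(O')$ for every invariant probability measure $\mu$.

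\begin{cor}\label{groupoids}
For each $t\in\{2,3,\ldots,\infty\}$ there is a second countable, Hausdorff, minimal, principal, amenable \'etale groupoid $\cG$ with compact unit space and a unique invariant probability measure such that the simple stably finite algebra $C^*(\cG)$ has stable rank $t$. The groupoid is an increasing union of compact open subgroupoids. It has clopen sets of units of arbitrarily small measure that are not subequivalent to their complements, so it does not have dynamical comparison.
\end{cor}
\begin{proof}
Take the data used for Theorem~\ref{main}, and let $\cG$ be as in Lemma~\ref{groupoid}. It is minimal by Lemma~\ref{simple}, and $C^*(\cG)\cong A$ has stable rank $t$. Invariant probability measures of a principal groupoid correspond bijectively to tracial states on its reduced $C^*$-algebra. So there is exactly one such measure, and it gives $O_n$ measure $\tau(e_n)=2^{-n}$.

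Suppose that open bisections $B_1,\ldots,B_l$ make $O_n$ subequivalent to its complement. Choose a partition of unity $h_1,\ldots,h_l$ on $O_n$ subordinate to their sources. Let $w_j\in C_c(\cG)$ be supported in $B_j$, with value $h_j(x)^{1/2}$ at the arrow of $B_j$ with source $x$, and put $w=\sum_jw_j$. Since the ranges are disjoint and avoid $O_n$, we have $w^*w=e_n$ and $e_nw=0$. This contradicts Lemma~\ref{comparison} with $k=1$.
\end{proof}

\end{document}
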